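# On the zeros of counting polynomials for β-ensembles and totally nonnegative matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $\beta>0$, the number of points of a $\beta$-ensemble in an interval is distributed as a sum of independent Bernoulli variables. The same holds for every gas on the line with a convex nonincreasing pair potential. The proof factors the interaction into the basic ratios of Boocher and Froehle and then applies a theorem on the zeros of sums over height functions. We also show that
$$\sum_I z^{|I|}\det A_I\,\det B_{I^c}$$
has only real zeros when $A$ and $B$ are totally nonnegative. This extends a theorem of Borcea and Brändén to such matrices and settles a question recorded by Skandera.

## 1. Introduction

Let $\mu$ be a $\sigma$-finite Borel measure on $\mathbb R$ without atoms, and let $U:(0,\infty)\to\mathbb R$ be convex and nonincreasing. A *convex gas* is a random vector $(x_1,\dots,x_N)$ whose law is proportional to
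$$\prod_{i<j}e^{-U(|x_i-x_j|)}\,d\mu(x_1)\cdots d\mu(x_N), \tag{1}$$
where the total mass is assumed finite and positive. The choice $U(r)=-\beta\log r$, with $\beta>0$, gives the *$\beta$-ensembles*. The substitution $x=\tan(\theta/2)$ puts the circular ensembles in this form too. Other examples are the Riesz gases, $U(r)=r^{-s}$ with $s>0$.

For an interval $J$, let $\#J$ be the number of points in $J$. We call $\mathbb E\,z^{\#J}$ the *counting polynomial* of $J$. Its zeros are all real if and only if $\#J$ is distributed as a sum of independent Bernoulli variables.

For $\beta=2$ the zeros are real because the process is determinantal with a Hermitian kernel [13]. Forrester and Lebowitz [9] used this fact to prove a local central limit theorem, and they reached $\beta=4$ in the bulk through identities between gap probabilities. Kargin [14] treated certain Pfaffian processes. These methods need a kernel, and none is available for general $\beta$. There one has central limit theorems [15, 16] and Berry–Esseen bounds [7], but to our knowledge the location of the zeros has remained open.

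A similar question arises for matrices. Write $A_I$ for the principal submatrix of an $n\times n$ matrix $A$ indexed by $I\subseteq[n]=\{1,\dots,n\}$, with $\det A_\emptyset=1$. Borcea and Brändén [4] proved Johnson's conjecture that $\sum_I z^{|I|}\det A_I\det B_{I^c}$ has only real zeros when $A$ is positive definite and $B$ is Hermitian. They deduced Newton's and Maclaurin's inequalities for the averages
$$F_k(A)=\binom nk^{-1}\sum_{|I|=k}\det A_I\,\det A_{I^c}. \tag{2}$$
For totally nonnegative $A$, Skandera and Soskin [21] showed that this sequence is unimodal. Skandera [20, §1] lists the two inequalities as unknown. The proof in [4] does not apply, since $\det(\operatorname{diag}(z_1,\dots,z_n)+A)$ need not be a stable polynomial.

In this paper we answer both questions with one theorem (Theorem 5.2). We start from the idea of Boocher and Froehle [3] of factoring a ratio of minors into basic ratios, each bounded by 1. Applied to (1), their factorization replaces the pair interaction by one Gaussian factor for each interval of sites. The bound by 1 allows each factor to be built from steps that take only two values. Our main new tool, Theorem 3.2, gives a zero-free region for every system of such steps.

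### 1.1 Totally Nonnegative Matrices

A real matrix is *totally nonnegative* if none of its minors is negative. We need one classical fact, due to Whitney and Loewner (see [8]). Every totally nonnegative $n\times n$ matrix is a limit of products of positive diagonal matrices and *elementary* matrices
$$\mathrm{Id}+tE_{i,i+1},\qquad \mathrm{Id}+tE_{i+1,i}\qquad(t>0).$$

### 1.2 Height Functions

A *height system* is a finite connected directed multigraph without loops, with vertex set $V$ and an integer $c_e$ on each edge. A *height function* is a map $h:V\to\mathbb Z$, taken up to an additive constant, such that
$$h(b)-h(a)\in\{c_e,\,c_e+1\}\qquad\text{for every edge }e=(a,b). \tag{3}$$
There are finitely many height functions. They are equivalent to the graph orientations studied by Propp [18]. Two parallel edges with constants $c-1$ and $c$ force $h(b)-h(a)=c$, so we may also impose equalities.

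A *field* is a vector $\lambda\in\mathbb C^V$ whose coordinates sum to zero. We put
$$Z(\lambda)=\sum_h e^{\langle\lambda,h\rangle},\qquad \langle\lambda,h\rangle=\sum_{a\in V}\lambda_ah(a).$$
Any factor $t^{h(b)-h(a)}$ with $t>0$ is given by a real field.

A *spine* is a path $v_0,\dots,v_n$ whose edges $(v_{i-1},v_i)$ have constant $0$. A spine assigns to each height function the set
$$I(h)=\{i\in[n]:h(v_i)-h(v_{i-1})=1\}.$$

**Definition 1.1.** A *height weight* is a function on subsets of $[n]$ of the form
$$w(I)=C\sum_{h:\,I(h)=I}e^{\langle\kappa,h\rangle},$$
for some height system with a spine, a real field $\kappa$, and $C>0$. A weight is *admissible* if it is a pointwise limit of height weights.

## 2. Operations Which Preserve Admissible Weights

Limits and positive multiples of admissible weights are admissible. We record four further operations, and then show that principal minors give admissible weights.

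**Lemma 2.1.** *If $w$ and $w'$ are admissible, then so are*
$$I\mapsto w(I)w'(I),\qquad I\mapsto w(I^c),\qquad I\mapsto w(I)\mathbf 1_{\{|I|=N\}}.$$

*Proof.* It is enough to treat height weights. For the product, glue the two systems along their spines and add the fields.

For the complement, let $d(v_i)=i$, and let $d=0$ off the spine. The functions $h'=d-h$ are the height functions for the constants $d(b)-d(a)-c_e-1$. These constants vanish on the spine, and $I(h')=I(h)^c$. Use the field $-\kappa$ and the constant $Ce^{\langle\kappa,d\rangle}$.

For the last weight, impose $h(v_n)-h(v_0)=N$. ∎

For every integer $k$, write $\binom k2=k(k-1)/2$.

**Lemma 2.2 (Gaussian Factors).** *Let $0<q<1$, and let $a\ne b$ be vertices of a height system. For each $M\ge1$ one can attach a new path from $a$ to $b$, with a real field, so that summing over its inner vertices gives a positive constant times $g_M(h(b)-h(a))$. Here*
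$$0\le g_M(k)\le q^{\binom k2},\qquad \lim_{M\to\infty}g_M(k)=q^{\binom k2}.$$

*In particular, if $w$ is admissible, $L\subseteq[n]$ is an interval and $0<q\le1$, then $w(I)\,q^{\binom{|I\cap L|}2}$ is admissible.*

*Proof.* Take a path with $2M$ edges, numbered $j=-M,\dots,M-1$. Give edge $j$ the constant $-1$ if $j<0$ and $0$ otherwise. Give an increment $\delta$ along edge $j$ the weight $q^{j\delta}$. By the $q$-binomial theorem, the total increment has generating function
$$\prod_{j=1}^{M}(1+q^jz^{-1})\prod_{j=0}^{M-1}(1+q^jz)=\sum_{k=-M}^Mq^{\binom k2}\binom{2M}{M+k}_{\!q}z^k .$$
The $q$-binomial coefficient enumerates partitions in an $(M+k)\times(M-k)$ box. It therefore increases to $\prod_{j\ge1}(1-q^j)^{-1}$ as $M\to\infty$. Dividing the coefficient of $z^k$ by this product gives $g_M(k)$.

For the last statement, note that $|I(h)\cap\{i,\dots,j\}|=h(v_j)-h(v_{i-1})$. The case $q=1$ is trivial. ∎

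**Proposition 2.3.** *If $A$ is totally nonnegative, then $I\mapsto\det A_I$ is admissible.*

*Proof.* By Section 1.1 we may assume that $A=A_1\cdots A_r$, where $r\ge2$ and each factor is elementary or positive diagonal. The Cauchy–Binet formula gives
$$\det A_I=\sum_{I=I_0,I_1,\dots,I_r=I}\ \prod_{s=1}^r\det A_s(I_{s-1}|I_s), \tag{4}$$
where $A_s(I|I')$ has row set $I$ and column set $I'$.

Take vertices $(s,i)$ with $s\in\mathbb Z/r\mathbb Z$ and $0\le i\le n$. Join $(s,i-1)$ to $(s,i)$ by an edge with constant $0$. We encode a term of (4) by $h(s,i)=|I_s\cap[i]|$.

Suppose $A_s=\mathrm{Id}+tE_{i,i+1}$. Its minor equals $1$ if $I_s=I_{s-1}$. It equals $t$ if $I_s$ is obtained from $I_{s-1}$ by replacing $i$ with $i+1$, and it vanishes otherwise. So the minor is nonzero exactly when
$$h(s,j)=h(s-1,j)\quad(j\ne i),\qquad h(s-1,i)-h(s,i)\in\{0,1\},$$
and then it equals $t^{h(s-1,i)-h(s,i)}$. For $\mathrm{Id}+tE_{i+1,i}$, exchange the two layers. For $\operatorname{diag}(d_1,\dots,d_n)$, the two layers must agree, and the minor is $\prod_id_i^{\,h(s,i)-h(s,i-1)}$.

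All these conditions can be written in the form (3), and all the weights are given by real fields. Taking layer $0$ as the spine shows that (4) is a height weight. ∎

## 3. A Necessary Condition for Admissible Weights

We now show that the generating function of an admissible weight has a large zero-free region. The proof removes one vertex at a time, so we must allow boundary conditions.

Let $W$ be a finite set of vertices, with edges as in (3). Let $S$ be a finite set of *stubs*, each stub $s$ being attached to a vertex $a(s)\in W$. The graph need not be connected, but every component must carry a stub. For $\eta\in\mathbb Z^S$, let $H(\eta)$ be the finite set of maps $h:W\to\mathbb Z$ that satisfy (3) and
$$h(a(s))\in\{\eta_s,\eta_s+1\}\qquad(s\in S).$$
Call $\eta$ *feasible* if $H(\eta)\neq\emptyset$. Define
$$Z_\eta(\lambda)=\sum_{h\in H(\eta)}e^{\langle\lambda,h\rangle}$$
on the convex set
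$$\Omega_W=\Big\{\lambda\in\mathbb C^W:\ \operatorname{Im}\lambda_a\ge0\text{ for all }a,\quad \sum_{a\in W}\operatorname{Im}\lambda_a<\pi\Big\}.$$

If $Z_\eta$ has no zero on $\Omega_W$, let $\varphi_\eta$ be the continuous branch of its argument that vanishes on $\mathbb R^W$. Adding $1$ to all heights multiplies $Z_\eta$ by $\exp\sum_a\lambda_a$, so
$$\varphi_{\eta+\mathbf 1}=\varphi_\eta+\sum_{a\in W}\operatorname{Im}\lambda_a. \tag{5}$$

**Proposition 3.1.** *If $\eta$ is feasible, then $Z_\eta$ has no zero on $\Omega_W$. If $\eta$ and $\eta'$ are feasible and $\eta\le\eta'$ coordinatewise, then $\varphi_\eta\le\varphi_{\eta'}$ on $\Omega_W$.*

*Proof.* We prove both statements by induction on $|W|$. If $W$ is empty, there are no stubs and $Z_\eta=1$.

Otherwise, take any stub $s$ and put $a=a(s)$. Fixing $h(a)=x$ leaves a system on $W'=W\setminus\{a\}$, described as follows.

- The stubs at $a$ are deleted, and the other stubs keep their values.
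- An edge $e=(a,b)$ becomes a stub at $b$ with value $x+c_e$.
- An edge $e=(b,a)$ becomes a stub at $b$ with value $x-c_e-1$.

Every component of $W'$ carries a stub. Denote the new boundary vector by $\eta[x]$. It is nondecreasing in $\eta$ and in $x$, and
$$\eta[x]\le\eta[x+1]\le\eta[x]+\mathbf 1. \tag{6}$$

Let $X(\eta)=\{h(a):h\in H(\eta)\}$. This is a nonempty subset of $\{\eta_s,\eta_s+1\}$, and $\eta[x]$ is feasible for each $x\in X(\eta)$. Writing $Z'$ and $\varphi'$ for the system on $W'$, we have
$$Z_\eta=\sum_{x\in X(\eta)}e^{x\lambda_a}Z'_{\eta[x]}. \tag{7}$$
By induction each summand is nonzero on $\Omega_W$, with continuous argument
$$\psi(\eta,x)=x\operatorname{Im}\lambda_a+\varphi'_{\eta[x]}.$$

Suppose (7) has two summands, indexed by $x$ and $x+1$. Then (5), (6) and the induction hypothesis give
$$0\le\psi(\eta,x+1)-\psi(\eta,x)\le\sum_{b\in W}\operatorname{Im}\lambda_b<\pi .$$
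Two nonzero complex numbers whose arguments differ by less than $\pi$ have a nonzero sum, with a unique argument lying between theirs. This argument is continuous in $\lambda$ and vanishes for real $\lambda$, so it equals $\varphi_\eta$. Thus, whether (7) has one summand or two, $Z_\eta\ne0$ and
$$\min_{x\in X(\eta)}\psi(\eta,x)\ \le\ \varphi_\eta\ \le\ \max_{x\in X(\eta)}\psi(\eta,x). \tag{8}$$

Now let $\eta\le\eta'$ be feasible and distinct. The stub $s$ was arbitrary, so we may choose it with $\eta_s<\eta'_s$. For all $x\in X(\eta)$ and $x'\in X(\eta')$ we then have
$$x\le\eta_s+1\le\eta'_s\le x'.$$
Hence $\eta[x]\le\eta'[x']$, and by induction $\psi(\eta,x)\le\psi(\eta',x')$. Applying (8) to both $\eta$ and $\eta'$ gives $\varphi_\eta\le\varphi_{\eta'}$. ∎

**Remark.** Proving that a sum is nonzero by inductively bounding the angles between its parts is a method we take from Barvinok [1]. The second statement of the proposition is a complex analogue of monotonicity in the boundary condition, as in Holley [11]. It removes the need for any assumption of weak interaction.

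**Theorem 3.2.** *If a height system has at least one height function, then $Z(\lambda)\ne0$ for every field $\lambda$ with*
$$\sum_{a\in V}|\operatorname{Im}\lambda_a|<2\pi .$$

*Proof.* We may assume $|V|\ge2$. Let $E$ be the space of real fields. For $o\in V$, consider the open simplex
$$\Delta_o=\{\theta\in E:\ \theta_a>0\text{ for }a\ne o,\ \ \theta_o>-\pi\}.$$
Normalize $h(o)=0$ and turn the edges at $o$ into stubs. Proposition 3.1 shows that $Z$ has no zero on $E+i\Delta_o$. If $D$ is a small open ball about $0$ in $E$, then $Z$ also has no zero on $E+iD$, because every term has positive real part there.

The set $O=D\cup\bigcup_o\Delta_o$ is open and connected. By Bochner's tube theorem [12, Theorem 2.5.10], a holomorphic function on $E+iO$ extends to $E+i\operatorname{conv}(O)$. Apply this to $1/Z$. The product of the extension with $Z$ is identically $1$, so $Z$ has no zero on the larger tube.

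Finally, $\operatorname{conv}(O)$ is open and convex, and its closure contains all the vectors $\pi(e_a-e_b)$. Their convex hull is $\{\theta\in E:\sum_a|\theta_a|\le2\pi\}$, so $\operatorname{conv}(O)$ contains the interior of this set. ∎

For $y\in\mathbb R^n$, put
$$T(y)=|y_1|+|y_2-y_1|+\dots+|y_n-y_{n-1}|+|y_n| .$$

**Corollary 3.3.** *Let $w$ be admissible and not identically zero. If $\zeta\in\mathbb C^n$ and $T(\operatorname{Im}\zeta)<2\pi$, then*
$$\sum_Iw(I)\exp\Big(\sum_{i\in I}\zeta_i\Big)\ne0 .$$

*Proof.* Set $\zeta_0=\zeta_{n+1}=0$. Then
$$\sum_{i\in I(h)}\zeta_i=\sum_{i=0}^n(\zeta_i-\zeta_{i+1})\,h(v_i),$$
so for a height weight the claim follows from Theorem 3.2. The region $T(\operatorname{Im}\zeta)<2\pi$ is open and convex. By Hurwitz's theorem, a locally uniform limit of zero-free holomorphic functions on it is zero-free or identically zero. Our limit is positive at $\zeta=0$. ∎

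## 4. Basic and Elementary Ratios of a Pair Interaction

A *pair interaction* is an array of positive numbers $\rho_{ij}$, $1\le i<j\le n$. We extend it by setting $\rho_{ij}=1$ when $i=0$ or $j=n+1$. The next definition and lemma are those of Boocher and Froehle [3, §4], with $\rho_{ij}$ in place of a Plücker coordinate.

**Definition 4.1.** An *elementary ratio* of $\rho$ is a number
$$R(i,i';j,j')=\frac{\rho_{ij'}\,\rho_{i'j}}{\rho_{ij}\,\rho_{i'j'}},\qquad 0\le i<i'<j<j'\le n+1 .$$
The *basic ratios* are $q_{ab}=R(a-1,a;b,b+1)$, for $1\le a<b\le n$.

**Lemma 4.2.** *We have*
$$R(i,i';j,j')=\prod_{i<a\le i'}\ \prod_{j\le b<j'}q_{ab}.$$

*Proof.* For fixed $a$, the product over $b$ telescopes to $R(a-1,a;j,j')$. The product of these over $a$ telescopes to $R(i,i';j,j')$. ∎

**Lemma 4.3.** *Let $y_1<\dots<y_n$, with $n\ge2$. Let $U$ be convex and nonincreasing, with $U(y_n-y_1)\ge0$. Then every basic ratio of $\rho_{ij}=e^{-U(y_j-y_i)}$ is at most $1$.*

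*Proof.* If $1<a<b<n$, the inequality $q_{ab}\le1$ reads
$$U(y_b-y_a)+U(y_{b+1}-y_{a-1})\ \ge\ U(y_b-y_{a-1})+U(y_{b+1}-y_a).$$
The two arguments on the right lie between those on the left and have the same sum. The inequality therefore follows from convexity.

If $b<n$, then $q_{1b}=\rho_{1b}/\rho_{1,b+1}$. If $a>1$, then $q_{an}=\rho_{an}/\rho_{a-1,n}$. Both are at most $1$ because $U$ is nonincreasing. Finally, $q_{1n}=\rho_{1n}\le1$. ∎

**Remark.** The differences $y_j-y_i$ are the $2\times2$ minors of the matrix with columns $(1,y_i)$. For the logarithmic potential and $1<a<b<n$, the number $q_{ab}$ is thus the $\beta$-th power of a basic ratio of minors. Its bound is the one obtained in [3] from the short Plücker relation. A bound by $1$ survives every positive power, which is why $\beta$ need not be an integer below.

## 5. A Factorization of the Interaction

**Proposition 5.1.** *For every pair interaction and every $I\subseteq[n]$,*
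$$\prod_{\substack{i<j\\ i,j\in I}}\rho_{ij}=\prod_{1\le a<b\le n}q_{ab}^{\binom{|I\cap[a,b]|}{2}}. \tag{9}$$
*If all basic ratios are at most $1$, this weight is admissible.*

*Proof.* By Lemma 4.2,
$$\rho_{ij}=R(0,i;j,n+1)=\prod_{a\le i,\ b\ge j}q_{ab}.$$
So $q_{ab}$ occurs on the left of (9) once for each pair contained in $I\cap[a,b]$. The constant weight $1$ is the height weight of a bare spine. Applying Lemma 2.2 once for each interval $[a,b]$ proves the second claim. ∎

For $f:\mathbb R\to\mathbb R$, define the *cyclic variation*
$$\operatorname{var}(f)=\sup_{y_1<\dots<y_n}\Big(|f(y_1)-f(y_n)|+\sum_{i=1}^{n-1}|f(y_{i+1})-f(y_i)|\Big).$$
The indicator of an interval, or of its complement, has cyclic variation at most $2$.

**Theorem 5.2 (Main Theorem).**

1. *Let $A^{(1)},\dots,A^{(m)}$ and $B^{(1)},\dots,B^{(l)}$ be totally nonnegative $n\times n$ matrices, where $m,l\ge0$. Let $\rho$ be a pair interaction whose basic ratios are at most $1$, and let $L\subseteq[n]$ be an interval. Then*
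$$\sum_{I\subseteq[n]}z^{|I\cap L|}\prod_{s=1}^m\det A^{(s)}_I\ \prod_{t=1}^l\det B^{(t)}_{I^c}\prod_{\substack{i<j\\ i,j\in I}}\rho_{ij}$$
*is identically zero or has only real nonpositive zeros. The same holds if the sum is restricted to $|I|=N$.*

2. *For every convex gas and every $f$ of finite cyclic variation,*
$$\mathbb E\exp\Big(u\sum_{j=1}^Nf(x_j)\Big)\ne0\qquad\text{whenever }u\in\mathbb C\text{ and }|\operatorname{Im}u|\cdot\operatorname{var}(f)<2\pi .$$

3. *For every convex gas, the counting polynomial of every interval has only real nonpositive zeros. In particular, this holds for all $\beta$-ensembles on the line and for arcs in the circular ensembles, for every $\beta>0$.*

*Proof.* (1) The weight is admissible by Lemma 2.1 and Propositions 2.3 and 5.1. Suppose it is not identically zero, and let $z\notin(-\infty,0]$. Take $\zeta_i$ to be the principal logarithm of $z$ for $i\in L$, and $0$ otherwise. Then $T(\operatorname{Im}\zeta)\le2|\arg z|<2\pi$, and Corollary 3.3 applies.

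(2) Call an entire function *good* if it is identically zero or has no zero in the strip $|\operatorname{Im}u|\operatorname{var}(f)<2\pi$. By Hurwitz's theorem, locally uniform limits of good functions are good.

First take sites $y_1<\dots<y_n$ with masses $m_i>0$, and put
$$w(I)=\mathbf 1_{\{|I|=N\}}\prod_{i\in I}m_i\prod_{\substack{i<j\\ i,j\in I}}e^{-U(y_j-y_i)} .$$
Adding a constant to $U$ only rescales $w$, so for $n\ge2$ we may assume that $U(y_n-y_1)\ge0$. The product of the masses is a principal minor of a diagonal matrix. Hence $w$ is admissible by Lemmas 2.1 and 4.3 and Propositions 2.3 and 5.1.

Apply Corollary 3.3 with $\zeta_i=u\,(f(y_i)-f(y_n))$, for which $T(\operatorname{Im}\zeta)\le|\operatorname{Im}u|\operatorname{var}(f)$. Since $|I|=N$ on the support of $w$, we conclude that
$$G(u)=\sum_Iw(I)\exp\Big(u\sum_{i\in I}f(y_i)\Big) \tag{10}$$
is good.

Next suppose that $\mu$ is finite with bounded support. Let $r_k(x)=\lfloor kx\rfloor/k$. Form the function $G_k$ in (10) from the atoms of the image of $\mu$ under $r_k$. Then $N!\,G_k(u)$ is the integral of
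$$\prod_{i<j}e^{-U(|r_k(x_i)-r_k(x_j)|)}\ \exp\Big(u\sum_jf(r_k(x_j))\Big)$$
against $\mu^{\otimes N}$, over the set where the $r_k(x_j)$ are distinct. The integrands are uniformly bounded for $u$ in a compact set, because $f$ is bounded and $e^{-U}$ is nondecreasing.

The function $U$ is continuous, $f$ has at most countably many discontinuities, and $\mu$ has no atoms. Almost every $(x_1,\dots,x_N)$ therefore has distinct coordinates, all of which are continuity points of $f$. By dominated convergence, $N!\,G_k$ converges locally uniformly to
$$\int\prod_{i<j}e^{-U(|x_i-x_j|)}\exp\Big(u\sum_jf(x_j)\Big)\,d\mu^{\otimes N}. \tag{11}$$
So (11) is good.

For general $\mu$, restrict it to an increasing sequence of bounded sets of finite measure that exhausts $\mathbb R$. Dominated convergence again shows that (11) is good. It is positive at $u=0$, so it has no zero in the strip.

(3) Apply (2) to the indicator of the interval, with $z=e^u$. Under $x=\tan(\theta/2)$, an arc becomes an interval or the complement of one. ∎

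**Remark.** Three examples show the limits of the theorem.

(a) The condition $\rho_{ij}\le1$ cannot replace the bound on basic ratios. Take $n=4$, $\rho_{12}=\rho_{13}=\rho_{14}=\varepsilon$, and all other entries equal to $1$. As $\varepsilon\to0$, the polynomial with $L=[4]$ and no matrix factors tends to $(1+z)^3+z$, which has two nonreal zeros.

(b) An arc cannot be replaced by a union of two arcs. Take $N=2$ on the circle, with $\mu$ concentrated symmetrically near the vertices of an inscribed square. Count the points near two opposite vertices. As $\beta\to\infty$, the counting polynomial tends to $(1+z^2)/2$.

(c) Principal minors cannot be raised to arbitrary positive powers. For the totally nonnegative matrix $A=(1+ij)_{i,j=1}^3$, the polynomial $\sum_I(\det A_I)^{p}z^{|I|}$ tends to $1+3z+3z^2$ as $p\to0$. We do not know whether every real $p\ge1$ is allowed.

## 6. Limit Theorems and Determinantal Inequalities

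We use the following estimate of Platonov (see [17]). There is an absolute constant $C$ such that every finite sum $X$ of independent Bernoulli variables, with mean $m$ and variance $\sigma^2>0$, satisfies
$$\sup_{k\in\mathbb Z}\left|\mathbb P(X=k)-\frac{e^{-(k-m)^2/2\sigma^2}}{\sqrt{2\pi}\,\sigma}\right|\le\frac C{\sigma^2}. \tag{12}$$
The estimate is unchanged by integer shifts. It also passes to limits in law along which the mean and variance converge. By Theorem 5.2, it holds for $\#J$ in every convex gas, with the same constant for all $N$, $U$, $\mu$ and $J$.

The $\mathrm{Sine}_\beta$ process is the translation-invariant bulk limit of the Gaussian $\beta$-ensembles [22], normalized to have density $1/2\pi$.

**Proposition 6.1.** *Let $\beta>0$, and let $X_\ell$ be the number of points of $\mathrm{Sine}_\beta$ in $[0,\ell]$. Then $X_\ell$ is distributed as a sum of countably many independent Bernoulli variables. It satisfies (12), with $\sigma^2\sim\frac2{\beta\pi^2}\log\ell$ as $\ell\to\infty$.*

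*Proof.* By [22] and Theorem 5.2, $X_\ell$ is a limit in law of Bernoulli sums with parameters $p_1^{(N)}\ge p_2^{(N)}\ge\cdots$. The variance of such a sum is at most its mean. Tightness and Chebyshev's inequality therefore bound the means by some $K$, and $p_i^{(N)}\le K/i$.

Pass to a subsequence along which the means converge and $p_i^{(N)}\to p_i$ for each $i$. Since $\sum_{i>r}(p_i^{(N)})^2\le K^2/r$, we obtain
$$\mathbb E\,z^{X_\ell}=e^{\gamma(z-1)}\prod_{i\ge1}(1-p_i+p_iz),\qquad \gamma\ge0,\quad \sum_ip_i\le K .$$
If $\gamma>0$, then $\mathbb P(X_\ell\ge k)\ge e^{-\gamma}\gamma^k/k!$. This contradicts the estimate $\mathbb P(X_\ell\ge k)=\exp(-\frac\beta2k^2\log k+O(k^2))$ of Holcomb and Valkó [10]. So $\gamma=0$, and (12) follows by truncating the sum.

By [16], $(X_\ell-\ell/2\pi)/\sqrt{\log\ell}$ converges in law to a normal variable of variance $2/(\beta\pi^2)$. This forces $\sigma\to\infty$, so the standardized Bernoulli sums also converge to a normal law. Comparing the two normalizations gives the asymptotic formula for $\sigma^2$. ∎

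We return to the averages (2).

**Proposition 6.2.** *If $A$ is a totally nonnegative $n\times n$ matrix and $1\le k\le n-1$, then*
$$F_k(A)^2\ge F_{k-1}(A)F_{k+1}(A),\qquad F_k(A)^{k+1}\ge F_{k+1}(A)^k\det A .$$

*Proof.* Apply Theorem 5.2(1) with $m=l=1$, $A^{(1)}=B^{(1)}=A$, $\rho=1$ and $L=[n]$. The polynomial $\sum_k\binom nkF_k(A)z^k$ is identically zero or has only real nonpositive zeros. The two claims are Newton's and Maclaurin's inequalities, since $F_0(A)=\det A$. The second is trivial when $\det A=0$. ∎

The second inequality is printed in [20] in the opposite direction, which already fails for $2\times2$ positive definite matrices.

Theorem 3.2 also applies directly to random surfaces. Take a finite connected graph and numbers $K_{ab}\ge0$ for pairs of distinct vertices. Consider integer-valued functions $g$ on the vertices, with prescribed values on a nonempty set, weighted by
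$$\exp\Big(-\sum_{\{a,b\}}K_{ab}\,(g(a)-g(b))^2\Big).$$

**Proposition 6.3.** *Let $u$ and $v$ be any two vertices.*

1. *Restrict to functions with $|g(a)-g(b)|=1$ on every edge, and assume that one exists. Then $(g(v)-g(u))/2$ is distributed as a constant plus a sum of independent Bernoulli variables.*

2. *Without this restriction, assume that $K_{ab}>0$ on every edge. Then $g(v)-g(u)$ satisfies (12) whenever its variance is positive.*

*Proof.* In the first case, put $h=(g-g_0)/2$ for a fixed allowed function $g_0$. The edge conditions then have the form (3). In the second case, put $h=g$. In both cases the prescribed values become equalities between heights.

Each factor with $K_{ab}>0$ is the product of a constant, a real field, and $q^{\binom{h(b)-h(a)}2}$ for some $q<1$. Replace the last of these by $g_M(h(b)-h(a))$, as in Lemma 2.2. For large $M$ we obtain a height system that has a height function, together with a real field $\kappa$.

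Apply Theorem 3.2 to $\kappa+(e_v-e_u)\log z$. It shows that $h(v)-h(u)$ is a shifted Bernoulli sum in this system. As $M\to\infty$, the laws and their moments converge by dominated convergence, which proves (2). In case (1) the supports stay bounded, so the generating polynomial of the limit has only real zeros as well. ∎

Case (1) includes uniform graph homomorphisms to $\mathbb Z$. It also includes the six-vertex height function with weights $c\ge\max(a,b)$, by placing the $K_{ab}$ on diagonals. Case (2) is the discrete Gaussian model at any temperature.

Log-concavity of such laws is due to Sheffield [19]. Gaussian scaling limits for particular lattices and parameters, such as [2], describe the whole field and do not follow from Proposition 6.3. What the proposition adds is that, on any sequence of graphs, a height difference obeys a local central limit theorem as soon as its variance diverges. For square ice, divergence of the variance was proved in [5, 6].
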